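\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\dto}{\dashrightarrow}
\DeclareMathOperator{\Eff}{Eff}
\DeclareMathOperator{\Mov}{Mov}
\DeclareMathOperator{\Nef}{Nef}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\PsAut}{PsAut}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}

\numberwithin{equation}{section}

\begin{document}
\title[The cone conjecture and Ricci-flat limits]{The cone conjecture and limits of Ricci-flat Calabi-Yau manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Morrison-Kawamata cone conjecture for a large class of Calabi-Yau threefolds, which contains the very general member of every family of toric hypersurfaces, and we prove its effective version in all dimensions. Both follow from the effective cone conjecture for all rationally connected klt Calabi-Yau pairs, which is also established here. As a consequence, we determine the non-collapsed Gromov-Hausdorff limits of Ricci-flat metrics on these threefolds when the K\"ahler class varies arbitrarily.
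\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a Calabi-Yau manifold, i.e. a smooth complex projective variety with $K_M\sim 0$. Each K\"ahler class $\alpha$ on $M$ contains exactly one Ricci-flat K\"ahler metric $g_\alpha$ (cf. \cite{Ya}). In \cite{RZ2}, Rong and Zhang ask how the Gromov-Hausdorff closure of the set of these metrics is related to an algebraic compactification of the parameter space. They fix the polarization and let the complex structure degenerate, and much is now known in that direction (cf. \cite{DS}, \cite{BL}, \cite{Li}).

In an extremal transition or a flop (cf. \cite{RZ1}) the K\"ahler class moves as well. Here the parameter space is the K\"ahler cone modulo $\Aut(M)$, and the question meets a basic obstacle: this quotient is not known to be of finite type. Morrison's cone conjecture \cite{Mo} was formulated in order to compactify it. We recall the conjecture in the form given by Kawamata \cite{Ka} and Totaro \cite{Tot}, together with the effective version of \cite{GLSW}.

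A {\it Calabi-Yau pair} $(Y,\Delta)$ is a projective klt pair with an effective $\Q$-divisor $\Delta$ such that $K_Y+\Delta\sim_\Q0$. Assume that $Y$ is $\Q$-factorial. Let $\Eff(Y)\subset N^1(Y)$ be the real cone generated by effective divisors, and let $\Mov^e(Y)$ and $\Nef^e(Y)$ be its intersections with the closed movable cone and with the nef cone. Denote by $\PsAut(Y,\Delta)$ the group of birational self-maps which preserve $\Delta$ and are isomorphisms in codimension one. The {\it effective, movable} and {\it nef cone conjectures} assert, respectively, that there are rational polyhedral fundamental domains for
$$\PsAut(Y,\Delta)\ \text{on}\ \Eff(Y),\qquad \PsAut(Y,\Delta)\ \text{on}\ \Mov^e(Y),\qquad \Aut(Y,\Delta)\ \text{on}\ \Nef^e(Y).$$
As in \cite{RZ2}, a {\it Calabi-Yau variety} is a projective variety with canonical singularities and trivial canonical sheaf. It is regarded as a pair with $\Delta=0$.

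We study $M$ through the total space of a complete family containing it, degenerate fibers included. The main result is:

\begin{theorem}\label{t1}
Let $\pi:\mathcal M\to B$ be a surjective morphism with connected fibers between normal projective varieties. Assume that $\mathcal M$ is klt and rationally connected, and that $-K_{\mathcal M}$ is $\Q$-linearly equivalent to the pull-back of an ample $\Q$-divisor. Let $M$ be a very general fiber. Assume that $M$ is a $\Q$-factorial Calabi-Yau variety, and that the restrictions of Weil divisors on $\mathcal M$ span $N^1(M)$.

Then the effective cone conjecture holds for $M$, and every rational pseudo-effective class on $M$ is effective. If $\dim M=3$, the movable and nef cone conjectures also hold, $M$ has finitely many small $\Q$-factorial modifications up to isomorphism, and every nef Cartier divisor on $M$ is numerically equivalent to a semiample $\Q$-divisor.

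Furthermore, these conclusions hold for the following varieties.
\begin{enumerate}
\item[(a)] A very general anticanonical hypersurface in a projective crepant $\Q$-factorial terminal toric model of any Gorenstein toric Fano variety of dimension at least $4$.
\item[(b)] The zero locus $M$ of a very general section of a globally generated vector bundle with determinant $-K_P$ on a rationally connected projective manifold $P$, provided that $M$ is connected and $N^1(P)\to N^1(M)$ is onto.
\end{enumerate}
\end{theorem}

The varieties in (a) are those of Batyrev \cite{Ba}. In dimension three they are smooth, and they come from the 473,800,776 reflexive polytopes classified in \cite{KS}. By a theorem of Lutz \cite{Lu}, Morrison's conjecture for the rational hull of the nef cone then passes to every smooth Calabi-Yau threefold which is deformation equivalent to one of them.

Theorem \ref{t1} is deduced from the following result, in which there is no restriction on the dimension or on the Iitaka dimension of $-K_Y$.

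\begin{theorem}\label{t2}
Let $(Y,\Delta)$ be a $\Q$-factorial Calabi-Yau pair with $Y$ rationally connected. Then the effective cone conjecture holds for $(Y,\Delta)$, and every rational pseudo-effective class on $Y$ is effective. If $\dim Y\leq3$, the movable and nef cone conjectures also hold, and $(Y,\Delta)$ has finitely many small $\Q$-factorial modifications up to isomorphism.
\end{theorem}

The cone conjectures are known for pairs of dimension two \cite{Tot} and for abelian varieties \cite{PS}; see \cite{AV} for hyperk\"ahler manifolds. For manifolds with holonomy $SU(n)$, $n\geq3$, the earlier results that we know of concern special families (cf. \cite{GM}, \cite{CO}, \cite{LP}, \cite{GLSW}) or cones relative to a fibration (cf. \cite{Ka}, \cite{FHS}). The result closest to Theorem \ref{t2} is due to F. Xu \cite{Xu1}, who treats pairs with $\dim Y\leq4$ and $\kappa(-K_Y)\geq\dim Y-2$ by the minimal model program.

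Our proof moves a big class in the direction of $K_Y$ until it reaches the boundary of the effective cone, where it defines a Fano type fibration. Repeating this on the base, we express the class through divisors of uniformly bounded degree on a bounded birational model. Birkar's theorems on Fano type fibrations (cf. \cite{Bi1}, \cite{Bi2}) are essential here, and towers of such fibrations were used for boundedness in \cite{BDS} and \cite{Bi2}. The new point is that the tower can be adapted to an arbitrary big class, so that it bounds the generators of a cone containing that class. Hodge theory then leaves finitely many models. This last idea goes back to Szendr\H{o}i \cite{Sz}; for pairs see \cite{Xu2}.

Returning to Ricci-flat metrics, we obtain:

\begin{theorem}\label{t3}
Let $M$ be a smooth threefold as in Theorem \ref{t1} with $H^1(M,\mathcal O_M)=0$. Fix a norm on $H^2(M,\R)$, and put $|\alpha|=\inf_{\gamma\in\Aut(M)}\|\gamma^*\alpha\|$. There is a constant $C>0$ such that, for every K\"ahler class $\alpha$,
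$$C^{-1}|\alpha|\leq {\rm diam}_{g_\alpha}(M)^2\leq C|\alpha|.$$
Furthermore, there are finitely many Calabi-Yau varieties $M_1,\dots,M_k$, each having $M$ as a crepant resolution, with the following property. If $\alpha_j$ is any sequence of K\"ahler classes with $\inf_j\alpha_j^3>0$, and
$$(M,g_{\alpha_j})\stackrel{d_{GH}}\longrightarrow(X,d_X)$$
with $X$ compact, then $(X,d_X)$ is the metric completion of a Ricci-flat K\"ahler metric on the regular locus of some $M_i$.
\end{theorem}

In \cite{RZ1} and \cite{CT} the limit is identified when the classes $\alpha_j$ converge. Theorem \ref{t3} shows that no other non-collapsed limits occur.

Finally, we point out what is not proved. Theorem \ref{t1} does not apply to every Calabi-Yau manifold; for instance it says nothing about rigid ones. In dimension at least four, we obtain the movable and nef statements of Theorems \ref{t1} and \ref{t2} only under the assumption that good minimal models exist in that dimension.

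\section{Proof of Theorem \ref{t2}}

We use the language of \cite{KM}. We write $a(E)$ for the log discrepancy of a prime divisor $E$ over a pair, and the pair is $\epsilon$-lc if $a(E)\geq\epsilon$ for all $E$. For Weil $\Q$-divisors, $N\preceq N'$ means that $N'-N$ is $\Q$-linearly equivalent to an effective $\Q$-divisor. A rationally connected klt variety has $H^1(\mathcal O)=0$, so numerical and $\R$-linear equivalence agree on it.

A {\it birational contraction} $\phi:Y\dto Y'$ is a birational map to a normal projective variety whose inverse contracts no divisor. If $(Y,\Delta)$ is a Calabi-Yau pair, then so is $(Y',\phi_*\Delta)$. The two pairs have the same log discrepancies, since these are computed from the same pluricanonical form.

The following known results will be used.

\smallskip
\noindent{\bf (A)} (\cite[Theorem 1.2, Corollaries 1.4.3 and 3.9.2]{BCHM}) Let a $\Q$-factorial klt pair be projective over a base. If its boundary is relatively big and its log canonical divisor is relatively pseudo-effective, then it has a relative minimal model, on which the log canonical divisor is relatively semiample. Any set of exceptional divisors with $a(E)\leq1$ over a klt pair is the set of exceptional divisors of a projective birational morphism from a $\Q$-factorial variety.

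\smallskip
\noindent{\bf (B)} Let $(Y,\Delta)$ be an $\epsilon$-lc Calabi-Yau pair of dimension $n$, and let $Y\to Z$ be a contraction over which $\Delta$ is big. For a prime divisor $P$ over $Z$, put
$$t_P=\inf\{a(E)/m:\ \ord_E|_{\C(Z)}=m\ord_P,\ m\geq1\}.$$
Then $t_P\geq\delta$ for a constant $\delta=\delta(n,\epsilon)>0$ (\cite[Theorem 1.1]{Bi2}). On a suitable resolution $Z^\sharp$ of $Z$ we have $K_{Z^\sharp}+B^\sharp+J^\sharp\sim_\Q0$, where the log discrepancies of $(Z^\sharp,B^\sharp)$ are the $t_P$, and the moduli part $J^\sharp$ is the pull-back of a nef and big $\Q$-divisor under a contraction (\cite{Am1}, \cite[Theorem 3.3]{Am2}).

\smallskip
\noindent{\bf (C)} (\cite[Theorem 1.6]{Bi2}) The rationally connected $\epsilon$-lc projective $n$-folds with $K\sim_\Q0$ are bounded up to isomorphism in codimension one.

\smallskip
\noindent{\bf (D)} (\cite[Theorem 1.3]{Bi1}) Fix $n,r,\epsilon$. Consider projective $\epsilon$-lc pairs $(Y,\Theta)$ of dimension $n$, with a contraction $q:Y\to Z$ and a very ample divisor $H_Z$, such that $-K_Y$ is big over $Z$, $K_Y+\Theta\sim_\R q^*L$, $H_Z-L$ is ample, and $H_Z^{\dim Z}\leq r$. Then the couples $(Y,G)$, where $G$ is reduced and $\frac12G\leq\Theta$, are log bounded.

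\smallskip
\noindent{\bf (E)} (\cite[Theorem 1.8]{HMX}) Let $(\mathcal W,\Theta)$ be a klt pair which is projective and simple normal crossing over a smooth variety $T$, with $\Theta$ big over $T$. If $m\Theta$ is integral, then $h^0(W_s,m(K_{W_s}+\Theta_s))$ is independent of $s\in T$.

\smallskip
\noindent{\bf (F)} (\cite[Theorem 1.1]{CDK}) For a polarized integral variation of Hodge structure of weight zero over a smooth variety $T$, the integral Hodge classes of bounded norm form an algebraic variety which is finite over $T$.

\smallskip
\noindent{\bf (G)} (\cite[Theorem 3.3]{Am2}) A family of Calabi-Yau pairs whose moduli b-divisor is $\Q$-linearly trivial becomes a product over a dense open set after a generically finite base change.

\smallskip
\noindent{\bf (H)} (\cite[Theorem 3.8, Proposition 4.1, Application 4.14]{Lo}) Let $\Gamma$ be a linear group preserving a lattice and an open convex cone $\mathcal C$ whose closure contains no line. Let $\mathcal C^+$ be the convex hull of the rational points of $\overline{\mathcal C}$. Suppose that $\Gamma\cdot\Pi\supset\mathcal C$ for a rational polyhedral cone $\Pi\subset\mathcal C^+$. Then every rational polyhedral cone in $\mathcal C^+$ is covered by finitely many translates of $\Pi$, and $\Gamma$ has a rational polyhedral fundamental domain on $\mathcal C^+$.

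\smallskip
Let $Y$ be $\Q$-factorial and projective, let $\phi:Y\dto Y'$ be a birational contraction, and let $H$ be very ample on $Y'$. Define $\Pi(\phi,H)\subset\Eff(Y)$ to be the cone generated by the integral Weil divisors $N$ on $Y$ with
\begin{equation}\label{gen}
0\preceq N,\qquad \phi_*N\preceq H.
\end{equation}
Let $E_1,\dots,E_k$ be the prime divisors contracted by $\phi$, and put
$$L(\phi,H)=\phi^*H+E_1+\dots+E_k.$$
Here $\phi^*$ means pull-back to a common resolution followed by push-forward to $Y$.

\begin{lemma}\label{l1}
The cone $\Pi(\phi,H)$ is generated by the integral divisors $N$ with $0\preceq N\preceq L(\phi,H)$. In particular it is rational polyhedral.
\end{lemma}

\begin{proof}
Write $L=L(\phi,H)$. These divisors satisfy (\ref{gen}), and the $E_j$ are among them. Suppose that $N$ satisfies (\ref{gen}), say $N\sim_\Q D\geq0$ and $H\sim_\Q\phi_*D+D'$ with $D'\geq0$. Subtracting non-negative integral multiples of the $E_j$ from $N$, we may assume that $D$ has coefficient less than one along each $E_j$. The divisor $\phi^*(\phi_*D+D')$ is effective, and it is at least $D$ along all other prime divisors. Hence $N\preceq L$.

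The classes of integral divisors form a lattice in $N^1(Y)$. The pseudo-effective cone contains no line, so the set of $N$ with $N$ and $L-N$ pseudo-effective is compact. Thus there are finitely many generators.
\end{proof}

We note that a general projection $Y'\to\PP^n$, $n=\dim Y'$, gives
\begin{equation}\label{proj}
-K_{Y'}\preceq(n+1)H,\qquad G\preceq(G\cdot H^{n-1})H
\end{equation}
for every reduced divisor $G$ on $Y'$. The first inequality is the ramification formula, and the second follows by pulling back the image of $G$.

\begin{lemma}\label{l2}
Fix $n$, $v$ and a finite set $\Phi\subset\Q$. Consider the Calabi-Yau pairs $(Y',\Delta')$ of dimension $n$ with coefficients in $\Phi$, embedded by a very ample divisor $H$ with $H^n\leq v$. They occur as fibers of finitely many families $\mathcal Y\subset\PP^N\times T$ over smooth varieties $T$, each with a simultaneous log resolution $\mathcal W\to\mathcal Y$, such that the following holds.
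\begin{enumerate}
\item The exceptional divisors and the components of $\Delta'$ are the fibers of the components $D_a$ of a relative simple normal crossing divisor on $\mathcal W$.
\item For each pair in the family, the crepant pull-back of $\Delta'$ to the fiber $W$ is $\Delta_W=\sum e_aD_a|_W$, where the numbers $e_a<1$ depend only on the family.
\item Every prime divisor over $(Y',\Delta')$ with $a(E)\leq1$ appears on $W$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (\ref{proj}), $\Delta'\cdot H^{n-1}\leq(n+1)v$, so the embedded pairs are log bounded. We obtain (1) by resolving, stratifying the base and making finite \'etale base changes. We may also fix the coefficients of the non-exceptional $D_a$. The equation $K_W+\sum e_aD_a=0$ in $H^2(W,\Q)$ is preserved by parallel transport, and the exceptional divisors are linearly independent. This gives (2).

By blowing up intersections of the $D_a$ as in \cite[Proposition 2.36]{KM}, with further \'etale base changes, we make the components with $e_a>0$ disjoint. Then every exceptional divisor over $W$ has $a(E)>1$.
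\end{proof}

The next lemma is the main step.

\begin{lemma}\label{l3}
For any $n$ and $\epsilon>0$ there is a constant $v=v(n,\epsilon)$ with the following property. Let $(Y,\Delta)$ be a $\Q$-factorial, rationally connected, $\epsilon$-lc Calabi-Yau pair of dimension $n$. Then every big class $A\in N^1(Y)$ lies in a cone $\Pi(\phi,H)$ with $H^n\leq v$.
\end{lemma}

\begin{proof}
We use induction on $n$, the case $n=0$ being trivial.

\smallskip
\noindent{\it Case 1: $\Delta\neq0$.} Let $u>0$ be the largest number such that $A_0=A-u\Delta$ is pseudo-effective. Choose an effective $\R$-divisor $\Theta$ in the class $A$. For small $\eta>0$ the pair $(Y,(1-\eta u)\Delta+\eta\Theta)$ is klt, its boundary is big, and its log canonical divisor is $\R$-linearly equivalent to $\eta A_0$. By (A) there are a minimal model $\psi:Y\dto Y_1$, a contraction $f:Y_1\to Z$ and an ample $\R$-divisor $A_Z$ such that
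\begin{equation}\label{dec0}
A\sim_\R u\Delta+\psi^*f^*A_Z+R_0,
\end{equation}
where $R_0\geq0$ is contracted by $\psi$. Since $A_0$ is not big, $\dim Z<n$. Since $\psi_*A$ is big, $\Delta_1=\psi_*\Delta$ is big over $Z$. If $Z$ is a point, all divisors on the base are taken to be zero in what follows.

We first make the base into a Calabi-Yau pair. Apply (B) to $f$. By Kodaira's lemma, $J^\sharp$ is $\Q$-linearly equivalent to a semiample divisor plus an arbitrarily small multiple of a fixed effective divisor. So there is $0\leq J\sim_\Q J^\sharp$ such that $(Z^\sharp,B^\sharp+2J)$ has non-negative log discrepancies. Let $\Delta_Z$ be the push-forward of $B^\sharp+J$. Then $(Z,\Delta_Z)$ is a Calabi-Yau pair, and
\begin{equation}\label{disc}
\delta/2\leq t_P/2\leq a(P,Z,\Delta_Z)\leq t_P
\end{equation}
for every prime divisor $P$ over $Z$.

For a prime divisor $E$ on $Y$, the restriction of $\ord_E$ to $\C(Z)$ is either trivial or of the form $m_E\ord_{P(E)}$, where $P(E)$ is a prime divisor over $Z$ and $m_E$ is a positive integer. We call $E$ horizontal or vertical accordingly. The divisors $P(E)$ are all the prime divisors of $Z$ and finitely many exceptional ones, and $t_{P(E)}\leq a(E)/m_E\leq1$. By (A) and (\ref{disc}) there is a birational morphism $\mu:\tilde Z\to Z$ such that $\tilde Z$ is $\Q$-factorial and its prime divisors are exactly the $P(E)$. With the crepant pull-back of $\Delta_Z$, it is a rationally connected $(\delta/2)$-lc Calabi-Yau pair.

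Define a linear map from Weil divisors on $\tilde Z$ to Weil divisors on $Y$ by
\begin{equation}\label{rho}
\rho(P)=\sum_{P(E)=P}m_EE.
\end{equation}
It preserves integral, effective and principal divisors, and $\rho(\mu^*A_Z)=\psi^*f^*A_Z$. Write $R_0=\rho(\sum c_PP)+R$, where each $c_P\geq0$ is as large as possible subject to $R\geq0$. Then over every prime divisor $P$ of $\tilde Z$ there is a divisor $E$ of $Y$ which is not a component of $R$. The divisor $\tilde A=\mu^*A_Z+\sum c_PP$ is big, and (\ref{dec0}) becomes
\begin{equation}\label{dec}
A\sim_\R u(-K_Y)+\rho(\tilde A)+R.
\end{equation}
By induction there are a birational contraction $\chi:\tilde Z\dto Z'$ and a very ample divisor $H_Z$ on $Z'$, of degree bounded in terms of $n$ and $\epsilon$, such that
\begin{equation}\label{ind}
\tilde A\sim_\R\sum a_iN_i,\qquad a_i\geq0,\qquad 0\preceq N_i,\qquad\chi_*N_i\preceq H_Z,
\end{equation}
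with $N_i$ integral.

Next we construct a model of $Y$ over $Z'$. Let $\mathcal S$ consist of
\begin{itemize}
\item the horizontal divisors of $Y$ which are not contracted by $\psi$, and
\item the vertical divisors $E$ of $Y$ which are not components of $R$ and for which $P(E)$ is a divisor on $Z'$.
\end{itemize}
This set contains all but finitely many prime divisors of $Y$, and no component of $R$. Every prime divisor of $Z'$ lies under a member of $\mathcal S$.

Take a common resolution $W$ of $Y$ and $Y_1$ with a morphism $p:W\to Z'$, and let $\Delta_W$ be the crepant pull-back of $\Delta$. We may assume that $\Delta_W$ and the divisors not in $\mathcal S$ have simple normal crossings. Choose a $\Q$-divisor $F\geq0$ whose components are exactly the prime divisors of $W$ not in $\mathcal S$, such that $\Delta_W+F$ has coefficients in $(0,1)$ along them. Then $(W,\Delta_W+F)$ is klt and $K_W+\Delta_W+F\sim_\Q F$. On the generic fiber of $p$, the boundary $\Delta_W+F$ is at least a small multiple of the pull-back of $\Delta_1$. So it is big over $Z'$. Let $q:Y'\to Z'$ be a relative minimal model given by (A). Only components of $F$ are contracted by $W\dto Y'$.

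We claim that all of them are contracted. Let $U\subset Z'$ be open, and let $h$ be a rational function on $p^{-1}(U)$ with poles only along $F$. Then $h$ has no pole on the generic fiber of $f$, so $h\in\C(Z)$. It has no pole along a prime divisor of $U$, because that divisor lies under a member of $\mathcal S$. Thus $p_*\mathcal O_W(mF)=\mathcal O_{Z'}$ whenever $mF$ is integral. The image of $F$ on $Y'$ has the same relative sections and is relatively semiample, so it is zero.

Therefore the prime divisors of $Y'$ are exactly the members of $\mathcal S$. The induced map $\phi:Y\dto Y'$ is a birational contraction, $\phi_*R=0$, and $\Delta'=\phi_*\Delta\sim_\Q-K_{Y'}$ is big over $Z'$.

Let $G$ be the pull-back of a general member of $|H_Z|$. It is reduced, the pair $(Y',\Delta'+\frac12G)$ is $\min(\epsilon,\frac12)$-lc, and its log canonical divisor is $\Q$-linearly equivalent to $\frac12q^*H_Z$. By (D), $(Y',G)$ is log bounded. By (\ref{proj}) there is a very ample divisor $H$ on $Y'$, with $H^n$ bounded in terms of $n$ and $\epsilon$, such that
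$$-K_{Y'}\preceq H,\qquad q^*H_Z\preceq H.$$

Every vertical divisor of $Y'$ lies over a divisor of $Z'$. So (\ref{rho}) also defines a map $\rho'$ from divisors on $Z'$ to divisors on $Y'$, which preserves $\preceq$, agrees with $q^*$ on Cartier divisors, and satisfies $\phi_*\rho=\rho'\chi_*$. By (\ref{ind}),
$$\phi_*\rho(N_i)\preceq q^*H_Z\preceq H.$$
Hence $-K_Y$, the divisors $\rho(N_i)$ and the components of $R$ all satisfy (\ref{gen}). By (\ref{dec}), $A\in\Pi(\phi,H)$.

\smallskip
\noindent{\it Case 2: $\Delta=0$.} By (C) and Lemma \ref{l2}, some variety isomorphic to $Y$ in codimension one has a resolution whose crepant coefficients lie in a finite set $\Phi$ depending only on $n$ and $\epsilon$. One of these coefficients is positive, since otherwise the canonical divisor of this rationally connected resolution would be $\Q$-linearly equivalent to an effective divisor. By (A) there is a birational morphism $\nu:\tilde Y\to Y$, with $\tilde Y$ being $\Q$-factorial and with one exceptional divisor $E$, such that
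$$K_{\tilde Y}+eE\sim_\Q0,\qquad 0<e\in\Phi.$$
Case 1 applies to $(\tilde Y,eE)$. It gives $\nu^*A\in\Pi(\tilde\phi,\tilde H)$ for a birational contraction $\tilde\phi:\tilde Y\dto Y_2$ with $\tilde H^n$ bounded. Put $L_Y=\nu_*L(\tilde\phi,\tilde H)$, a big divisor on $Y$. By Lemma \ref{l1}, $A$ is a non-negative combination of integral divisors $N$ with $0\preceq N\preceq L_Y$. It is therefore enough to find, on the ample model $\phi:Y\dto Y'$ of $L_Y$, a very ample divisor
\begin{equation}\label{goal}
H\sim_\Q c\,\phi_*L_Y,\qquad c\geq1,
\end{equation}
with $H^n$ bounded in terms of $n$ and $\epsilon$.

Apply Lemma \ref{l2} to $(Y_2,e\tilde\phi_*E,\tilde H)$, and let $W$ be the resulting fiber of $\mathcal W\to T$. After stratifying $T$, we may add to the divisors $D_a$ the pull-back $G$ of a hyperplane, keeping relative simple normal crossings. By part (3) of the lemma every divisor of $\tilde Y$ appears on $W$, so $W\dto Y$ is a birational contraction. Let $F$ be its reduced exceptional divisor, and let $E'$ be the sum of the divisors other than $E$ which are contracted by $\tilde\phi$. Both are sums of some of the $D_a$. There are finitely many choices for the family and for these two sums, and we fix one.

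The push-forward of $G+E'$ to $Y$ is linearly equivalent to $L_Y$. Write $\Delta_W=\Delta^+-\Delta^-$ for the positive and negative parts; both are supported on $F$. For a positive integer $k$ and a small rational $\eta>0$, the boundary
$$\Theta_{k,\eta}=\Delta^++\eta(G+E'+kF)$$
is defined on $\mathcal W$ and satisfies the hypotheses of (E). On $W$ we have $K_W+\Theta_{k,\eta}\sim_\Q\Delta^-+\eta(G+E'+kF)$. So, for sufficiently divisible $m$,
\begin{equation}\label{sec}
H^0(W,m(K_W+\Theta_{k,\eta}))\subset H^0(Y,m\eta L_Y).
\end{equation}
Since $L_Y$ is $\Q$-Cartier, equality holds once $k$ exceeds a number depending on $(Y,L_Y,W)$.

Compare two members of our family, using a $k$ which is large enough for both. By (E), the Hilbert functions of their divisors $L_Y$ agree in sufficiently divisible degrees. Now fix $k$ and $\eta$ for which (\ref{sec}) is an equality for one member. By (E) again, it is an equality for every member in sufficiently divisible degrees. Thus $Y'$ is the log canonical model of $(W,\Theta_{k,\eta})$, for a boundary which no longer depends on the member.

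The relative log canonical algebra of $(\mathcal W,\Theta_{k,\eta})$ over $T$ is finitely generated by (A), and it commutes with restriction to fibers by (E). Choose $m_0\geq1/\eta$ such that $m_0\Theta_{k,\eta}$ is integral and the $m_0$-th Veronese subalgebra is generated in degree one. It defines on each $Y'$ a very ample divisor of a fixed degree, which satisfies (\ref{goal}) with $c=m_0\eta$.
\end{proof}

\begin{lemma}\label{l4}
Let $(Y,\Delta)$ be as in Theorem \ref{t2}, of dimension $n$, and let $v>0$. Consider the pairs $(\phi,H)$, where $\phi:Y\dto Y'$ is a birational contraction and $H$ is very ample with $H^n\leq v$. Up to isomorphisms of $Y'$, linear equivalence of $H$ and the action of $\PsAut(Y,\Delta)$, there are finitely many of them.
\end{lemma}

\begin{proof}
We first show that the polarized pairs $(Y',\phi_*\Delta,H)$ fall into finitely many isomorphism classes. Take one of the families of Lemma \ref{l2}, and let $\Sigma\subset T$ be the set of points which represent these pairs. By Noetherian induction we may assume that $\Sigma$ is Zariski dense, and it suffices to prove that the fibers over a dense open set are isomorphic. We may shrink $T$ and pass to generically finite covers.

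Let $r$ be the least positive integer with $r(K_Y+\Delta)\sim0$. The divisor $r(K_{\mathcal W/T}+\sum e_aD_a)$ is trivial on the fibers over $\Sigma$. By semicontinuity it is trivial on all fibers. So, after shrinking $T$, we have a family of Calabi-Yau pairs $\mathcal Y\to T$ with a relative $r$-canonical form whose divisor on $\mathcal W$ is $-r\sum e_aD_a$. Take an $r$-th root $\Omega$ of this form and an equivariant resolution of the resulting cyclic cover. After shrinking $T$ again we get a smooth projective family $\mathcal V\to T$. By the klt condition, $\Omega_s$ is square integrable and hence holomorphic on $V_s$. It spans its eigenspace in $H^{n,0}(V_s)$, because a rational function $h$ on $Y_s$ with $h\Omega_s$ square integrable has no poles. For $s\in\Sigma$ the manifold $V_s$ is birational to the fixed manifold $V$ constructed in the same way from $(Y,\Delta)$.

Let $\Lambda\subset H^n(V,\mathbb Z)/{\rm torsion}$ be the smallest saturated Hodge substructure whose complexification contains $H^{n,0}(V)$. A smooth blow-up adds to $H^n$ an orthogonal summand without $(n,0)$-part. So, by weak factorization, $\Lambda$ with its intersection form is a birational invariant. It is primitive for every polarization, since primitive cohomology is a saturated Hodge substructure containing $H^{n,0}$. For each $s\in\Sigma$ we thus have an isometric embedding of polarized Hodge structures
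$$\iota_s:\Lambda\longrightarrow H^n_{\rm prim}(V_s,\mathbb Z)/{\rm torsion}.$$
It is an integral Hodge class in ${\rm Hom}(\Lambda,H^n_{\rm prim}(V_s))$, whose squared norm is the rank of $\Lambda$.

By (F) and the density of $\Sigma$, after a generically finite base change one of the $\iota_s$ extends to a flat section which is everywhere of type $(0,0)$. Its image is a constant subvariation. Since $h^{n,0}(V_s)=h^{n,0}(V)$, this subvariation contains $H^{n,0}(V_s)$ for all $s$. Hence the eigenlines $\C\Omega_s$ form a flat subbundle with trivial monodromy. After a base change making the local monodromies unipotent, the moduli b-divisor is the class of the canonical extension of this line bundle (cf. \cite{Am1}, \cite{Am2}). So it is $\Q$-linearly trivial, and by (G) we may assume that the family of pairs is a product. The polarization is then constant, because the fiber has $H^1(\mathcal O)=0$. This proves the first assertion.

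Now fix $(Y',\Delta',H)$. There are finitely many exceptional divisors over this klt pair with $a(E)\leq1$ (cf. \cite[Proposition 2.36]{KM}), and the divisors contracted by $\phi$ form a subset of them. If $\phi_1,\phi_2:Y\dto Y'$ both send $\Delta$ to $\Delta'$ and give the same subset, then $\phi_2^{-1}\phi_1$ is an isomorphism in codimension one. It preserves log discrepancies, so it belongs to $\PsAut(Y,\Delta)$.
\end{proof}

The last lemma is known (cf. \cite{GLSW}), and we recall the argument.

\begin{lemma}\label{l5}
Let $(Y,\Delta)$ be a $\Q$-factorial Calabi-Yau pair. Suppose that the $\PsAut(Y,\Delta)$-translates of a rational polyhedral cone $\Pi\subset\Eff(Y)$ cover the big cone. Then all the conclusions of Theorem \ref{t2} hold for $(Y,\Delta)$.
\end{lemma}

\begin{proof}
Apply (H) to the big cone $\mathcal C$. It gives $\Eff(Y)\subset\mathcal C^+=\PsAut(Y,\Delta)\cdot\Pi\subset\Eff(Y)$, together with a rational polyhedral fundamental domain.

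Assume that $\dim Y\leq3$, so that good minimal models exist (cf. \cite{Sh}, \cite{KMM}). The classes in $\Pi$ are, up to scale, the log canonical classes of a rational polytope of klt boundaries. By Shokurov's finiteness of models \cite{Sh}, $\Pi$ is a finite union of full-dimensional rational polyhedral cones $\Pi_a$, each with a birational contraction $\psi_a:Y\dto Y_a$ which preserves the section rings of the classes in $\Pi_a$ and makes them nef.

Let $Y'$ be a small $\Q$-factorial modification of $Y$. If the interior of a translate $g\Pi_a$ meets the ample cone of $Y'$, then $\psi_ag^{-1}$ induces a small birational morphism $Y_a\to Y'$, which must be an isomorphism. So $g\Pi_a\subset\Nef^e(Y')$. It follows that there are finitely many $Y'$ up to isomorphism of pairs, and that two such translates with the same index $a$ differ by an automorphism of the pair on $Y'$.

Let $\mathcal C'$ be the ample cone of $Y$ or the interior of its movable cone. By (A), the ample cones of small modifications are dense in the latter. Given an effective class $D\in\overline{\mathcal C'}$, take a rational polyhedral subcone of $\Eff(Y)$ which contains $D$ and an open subset of $\mathcal C'$. By (H) it is covered by finitely many $g\Pi_a$. Hence $D$ lies in some $g\Pi_a$ whose interior meets $\mathcal C'$. By the previous paragraph these translates lie in $\overline{\mathcal C'}$, and they form finitely many orbits under $\Aut(Y,\Delta)$, respectively $\PsAut(Y,\Delta)$. We conclude by applying (H) to the sum of a set of representatives.
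\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
The pair is $\epsilon$-lc for some $\epsilon>0$. By Lemma \ref{l3}, the big cone is covered by the cones $\Pi(\phi,H)$ with $H^n\leq v(n,\epsilon)$. For $g\in\PsAut(Y,\Delta)$ we have $g_*\Pi(\phi,H)=\Pi(\phi g^{-1},H)$, so these cones form finitely many orbits by Lemma \ref{l4}. The sum of a set of representatives is a rational polyhedral subcone of $\Eff(Y)$ by Lemma \ref{l1}, and Lemma \ref{l5} finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{t1}}

We replace $\mathcal M$ by a small $\Q$-factorialization. This does not change the fiber $M$, since $M$ is $\Q$-factorial. Choose $m$ such that $-mK_{\mathcal M}\sim\pi^*H_B$ with $H_B$ very ample. Let $G_1,\dots,G_l$ be general members of $|H_B|$, where $l=\dim|H_B|+2$, and put
$$\Delta=\frac1{ml}\sum_{i=1}^l\pi^*G_i.$$
By Bertini's theorem, $(\mathcal M,\Delta)$ is a Calabi-Yau pair.

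\begin{proof}[Proof of Theorem \ref{t1}]
Let $\Gamma\subset\PsAut(\mathcal M,\Delta)$ be the subgroup of finite index which fixes each component of $\Delta$. It acts projectively on $|-mK_{\mathcal M}|=|H_B|$ and fixes the projective frame $G_1,\dots,G_l$. So it acts trivially, and $\pi\circ g=\pi$ for all $g\in\Gamma$. By Theorem \ref{t2}, the $\Gamma$-translates of some rational polyhedral cone $\Pi\subset\Eff(\mathcal M)$ cover $\Eff(\mathcal M)$.

Let $\mathrm{res}:N^1(\mathcal M)\to N^1(M)$ be the restriction, which is onto. The lattice of divisor classes and the image of $\Gamma$ in $GL(N^1(\mathcal M))$ are countable. Since $M$ is very general, we may therefore assume the following.
\begin{itemize}
\item The generators of $\Pi$ restrict to effective classes on $M$.
\item A rational class on $\mathcal M$ is $\pi$-big if its restriction to $M$ is big. By convexity the same holds for real classes.
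\item Each element of the image of $\Gamma$ is represented by some $g$ which restricts to an element $g_M\in\PsAut(M)$ with $\mathrm{res}\circ g_*=(g_M)_*\circ\mathrm{res}$.
\end{itemize}
A $\pi$-big class becomes big after adding a multiple of $\pi^*H_B$. So every big class on $M$ is the restriction of a big class on $\mathcal M$, and the $\PsAut(M)$-translates of $\mathrm{res}(\Pi)\subset\Eff(M)$ cover the big cone of $M$. Now apply Lemma \ref{l5}. In dimension three, an effective nef $\Q$-divisor on $M$ is semiample by log abundance \cite{KMM}. It remains to treat (a) and (b).

\smallskip
(a) Let $\hat P\to P$ be the given model of the toric Fano variety $P$, and let $D=\{s_D=0\}$ be the toric boundary of $\hat P$. The system $|-K_{\hat P}|$ is the pull-back of an ample and base point free system. A general member $M=\{s=0\}$ is a terminal Calabi-Yau variety. By \cite[Theorem 1]{RS}, a general member of such a system on a normal projective variety of dimension at least four has the same class group as the ambient variety. Applying this to $P$, we see that the class group of $M$ is generated by the components of $M\cap D$. The intersection of $M$ with each component of $D$ is normal by Bertini's theorem, so its components are disjoint and therefore $\Q$-Cartier. Thus $M$ is $\Q$-factorial.

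Consider the degeneration of $M$ to the toric boundary,
$$\mathcal M=\{t_0s+t_1s_D=0\}\subset\hat P\times\PP^1,\qquad\pi:\mathcal M\to\PP^1.$$
The variety $\mathcal M$ is Cohen-Macaulay, and it is isomorphic to $\hat P$ away from $(M\cap D)\times\PP^1$. It is smooth at the generic points of this divisor, because $M$ meets $D$ transversally there. So $\mathcal M$ is normal and rational, and $-K_{\mathcal M}\sim\pi^*\mathcal O(1)$ by adjunction.

For two general members $M'$ and $M''$ of the pencil, the pairs $(\hat P,M')$ and $(\hat P,M'')$ are plt. Hence $(\hat P,\frac12(M'+M''))$ is klt. Its crepant pull-back to $\mathcal M$ has as boundary half the sum of two fibers, so $\mathcal M$ is klt. All members of the pencil other than $D$ meet $D$ in the same locus, and each component $Q$ of this locus is the restriction of the divisor $Q\times\PP^1\subset\mathcal M$. Thus the hypotheses of the theorem hold, and the conclusions are valid for all but countably many members of the pencil. In particular they are valid for a hypersurface whose coefficients are algebraically independent over $\Q$. Any two such hypersurfaces are conjugate under $\Aut(\C)$, so the conclusions hold for all of them.

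\smallskip
(b) Let $\mathcal E$ be the bundle, of rank $r$, and let $B=\PP^{h-1}$ be the space of lines in $H^0(P,\mathcal E)$. The universal zero locus $\mathcal M\subset P\times B$ is a $\PP^{h-r-1}$-bundle over $P$, so it is smooth and rationally connected. It is cut out by a section of $\mathcal E\boxtimes\mathcal O(1)$, and adjunction gives $-K_{\mathcal M}\sim\pi^*\mathcal O(h-r)$ with $h>r$. The remaining hypotheses are assumed in (b).
\end{proof}

\section{Proof of Theorem \ref{t3}}

By Serre duality $H^2(M,\mathcal O_M)=0$, so the K\"ahler cone of $M$ is its ample cone. By Theorem \ref{t1}, there are non-zero base point free divisors $H_1,\dots,H_l$ such that every K\"ahler class is equivalent under $\Aut(M)$ to a class
\begin{equation}\label{red}
\alpha=\sum_{i=1}^la_i\,c_1(H_i),\qquad a_i\geq0.
\end{equation}
Equivalent classes give isometric Ricci-flat metrics, so we need only consider classes of this form. Let $f_i:M\to\PP^{N_i}$ be the morphism defined by $H_i$, and let $\theta_i=f_i^*\omega_{FS}\in c_1(H_i)$.

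\begin{proof}[Proof of Theorem \ref{t3}]
The diameter of $g_\alpha$ is bounded when $\|\alpha\|$ is bounded (cf. \cite[Theorem 3.1]{To}). The upper bound follows by scaling.

For the lower bound, scale (\ref{red}) so that $\sum a_i=1$, and choose $i$ with $a_i\geq1/l$. Put $\theta=\sum a_j\theta_j$, and write the Ricci-flat form as $\omega=\theta+\sqrt{-1}\partial\overline\partial\varphi$ with $\sup\varphi=0$. The forms $\theta$ are semipositive and uniformly bounded, and $\omega^3/\alpha^3$ is a fixed smooth probability measure. Hence $\|\varphi\|_{C^0}\leq C_0$ for a constant independent of $\alpha$ (cf. \cite[Theorem A]{DGG}). Where $\tr_\omega\theta_i>0$, the Chern-Lu inequality gives
$$\Delta_\omega\log\tr_\omega\theta_i\geq-C_1\tr_\omega\theta_i,$$
and we also have $-\Delta_\omega\varphi\geq l^{-1}\tr_\omega\theta_i-3$. The maximum principle applied to $\log\tr_\omega\theta_i-l(C_1+1)\varphi$ yields $\theta_i\leq C_2\omega$. So the non-constant map $f_i$ has a uniform Lipschitz constant, and ${\rm diam}_{g_\alpha}(M)\geq c>0$. Scaling back,
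\begin{equation}\label{low}
{\rm diam}_{g_\alpha}(M)^2\geq C^{-1}\|\alpha\|\geq C^{-1}|\alpha|
\end{equation}
for every K\"ahler class of the form (\ref{red}).

For each subset $I\subset\{1,\dots,l\}$ such that $\sum_{i\in I}H_i$ is big, let $M\to M_I$ be the birational contraction defined by this divisor. It is crepant, so $M_I$ is a Calabi-Yau variety, and the complement of the exceptional locus maps isomorphically onto the regular locus of $M_I$. These are the varieties in the statement.

Let $\alpha_j$ be as in the theorem, and put each $\alpha_j$ in the form (\ref{red}). Since $X$ is compact, (\ref{low}) shows that $\|\alpha_j\|$ is bounded. By passing to a subsequence,
$$\alpha_j\longrightarrow\alpha_\infty=\sum_{i\in I}a_i\,c_1(H_i),\qquad a_i>0,\qquad\alpha_\infty^3>0.$$
Thus $\alpha_\infty$ is the pull-back of an ample class on $M_I$, and its null locus is the exceptional locus of $M\to M_I$. If this locus is empty, the metrics converge smoothly. Otherwise we apply \cite[Theorem 1.6]{CT}, which builds on \cite{RZ1}. It states that when K\"ahler classes converge to a nef and big class, the Ricci-flat metrics converge smoothly away from the null locus to a Ricci-flat K\"ahler metric, and in the Gromov-Hausdorff sense to its metric completion. This completion is $(X,d_X)$.
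\end{proof}

\begin{thebibliography}{99}

\bibitem{Am1} F. Ambro, {\it Shokurov's boundary property}, J. Differential Geom. 67 (2004).

\bibitem{Am2} F. Ambro, {\it The moduli b-divisor of an lc-trivial fibration}, Compos. Math. 141 (2005).

\bibitem{AV} E. Amerik, M. Verbitsky, {\it Morrison-Kawamata cone conjecture for hyperk\"ahler manifolds}, Ann. Sci. \'Ec. Norm. Sup\'er. 50 (2017).

\bibitem{Ba} V. Batyrev, {\it Dual polyhedra and mirror symmetry for Calabi-Yau hypersurfaces in toric varieties}, J. Algebraic Geom. 3 (1994).

\bibitem{Bi1} C. Birkar, {\it Boundedness of Fano type fibrations}, Ann. Sci. \'Ec. Norm. Sup\'er. 57 (2024).

\bibitem{Bi2} C. Birkar, {\it Singularities on Fano fibrations and beyond}, arXiv:2305.18770.

\bibitem{BCHM} C. Birkar, P. Cascini, C. Hacon, J. McKernan, {\it Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).

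\bibitem{BDS} C. Birkar, G. Di Cerbo, R. Svaldi, {\it Boundedness of elliptic Calabi-Yau varieties with a rational section}, J. Differential Geom. 128 (2024).

\bibitem{BL} H. Blum, Y. Liu, {\it Valuative independence for Calabi-Yau varieties}, arXiv:2604.27890.

\bibitem{CO} S. Cantat, K. Oguiso, {\it Birational automorphism groups and the movable cone theorem for Calabi-Yau manifolds of Wehler type via universal Coxeter groups}, Amer. J. Math. 137 (2015).

\bibitem{CDK} E. Cattani, P. Deligne, A. Kaplan, {\it On the locus of Hodge classes}, J. Amer. Math. Soc. 8 (1995).

\bibitem{CT} T. Collins, V. Tosatti, {\it K\"ahler currents and null loci}, Invent. Math. 202 (2015).

\bibitem{DGG} E. Di Nezza, V. Guedj, H. Guenancia, {\it Families of singular K\"ahler-Einstein metrics}, J. Eur. Math. Soc. 25 (2023).

\bibitem{DS} S. Donaldson, S. Sun, {\it Gromov-Hausdorff limits of K\"ahler manifolds and algebraic geometry}, Acta Math. 213 (2014).

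\bibitem{FHS} S. Filipazzi, C. Hacon, R. Svaldi, {\it Boundedness of elliptic Calabi-Yau threefolds}, arXiv:2112.01352.

\bibitem{GLSW} C. Gachet, H.-Y. Lin, I. Stenger, L. Wang, {\it The effective cone conjecture}, arXiv:2406.07307.

\bibitem{GM} A. Grassi, D. Morrison, {\it Automorphisms and the K\"ahler cone of certain Calabi-Yau manifolds}, Duke Math. J. 71 (1993).

\bibitem{HMX} C. Hacon, J. McKernan, C. Xu, {\it On the birational automorphisms of varieties of general type}, Ann. of Math. 177 (2013).

\bibitem{Ka} Y. Kawamata, {\it On the cone of divisors of Calabi-Yau fiber spaces}, Internat. J. Math. 8 (1997).

\bibitem{KMM} S. Keel, K. Matsuki, J. McKernan, {\it Log abundance theorem for threefolds}, Duke Math. J. 75 (1994); corrections, ibid. 122 (2004).

\bibitem{KM} J. Koll\'ar, S. Mori, {\it Birational geometry of algebraic varieties}, Cambridge University Press, 1998.

\bibitem{KS} M. Kreuzer, H. Skarke, {\it Complete classification of reflexive polyhedra in four dimensions}, Adv. Theor. Math. Phys. 4 (2000).

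\bibitem{LP} V. Lazi\'c, T. Peternell, {\it On the cone conjecture for Calabi-Yau manifolds with Picard number two}, Math. Res. Lett. 20 (2013).

\bibitem{Li} Y. Li, {\it Valuative independence and metric SYZ conjecture}, arXiv:2605.00516.

\bibitem{Lo} E. Looijenga, {\it Discrete automorphism groups of convex cones of finite type}, Compos. Math. 150 (2014).

\bibitem{Lu} W. Lutz, {\it The Morrison cone conjecture under deformation}, arXiv:2410.05949.

\bibitem{Mo} D. Morrison, {\it Compactifications of moduli spaces inspired by mirror symmetry}, Ast\'erisque 218 (1993).

\bibitem{PS} A. Prendergast-Smith, {\it The cone conjecture for abelian varieties}, J. Math. Sci. Univ. Tokyo 19 (2012).

\bibitem{RS} G. V. Ravindra, V. Srinivas, {\it The Grothendieck-Lefschetz theorem for normal projective varieties}, J. Algebraic Geom. 15 (2006).

\bibitem{RZ1} X. Rong, Y. Zhang, {\it Continuity of extremal transitions and flops for Calabi-Yau manifolds}, J. Differential Geom. 89 (2011).

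\bibitem{RZ2} X. Rong, Y. Zhang, {\it Degenerations of Ricci-flat Calabi-Yau manifolds}, Commun. Contemp. Math. 15 (2013).

\bibitem{Sh} V. Shokurov, {\it 3-fold log models}, J. Math. Sci. 81 (1996).

\bibitem{Sz} B. Szendr\H{o}i, {\it Some finiteness results for Calabi-Yau threefolds}, J. London Math. Soc. 60 (1999).

\bibitem{To} V. Tosatti, {\it Limits of Calabi-Yau metrics when the K\"ahler class degenerates}, J. Eur. Math. Soc. 11 (2009).

\bibitem{Tot} B. Totaro, {\it The cone conjecture for Calabi-Yau pairs in dimension 2}, Duke Math. J. 154 (2010).

\bibitem{Xu1} F. Xu, {\it On the cone conjecture for certain pairs of dimension at most 4}, arXiv:2405.20899.

\bibitem{Xu2} F. Xu, {\it On finiteness of fiber space structures of klt Calabi-Yau pairs in dimension 3}, arXiv preprint, 2025.

\bibitem{Ya} S.-T. Yau, {\it On the Ricci curvature of a compact K\"ahler manifold and the complex Monge-Amp\`ere equation, I}, Comm. Pure Appl. Math. 31 (1978).

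\end{thebibliography}

\end{document}
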